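\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmKY}{Theorem KY}
\newtheorem*{thmSY}{Theorem SY}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[A dynamical Borel-Cantelli lemma for arbitrary norms]{A dynamical Borel-Cantelli lemma for arbitrary norms\\ and improvements to Dirichlet's theorem}
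\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the space of unimodular lattices in $\R^d$, $d\ge2$. Fix any norm on $\R^d$, and let $K_r\subset X$ consist of the lattices whose minimum is within a factor $e^{-r}$ of the largest possible one. We prove a dynamical Borel-Cantelli lemma for the shrinking targets $K_r$ and every weighted diagonal flow, with an asymptotic formula for the number of hits. The proof rests on convexity and needs no classification of the critical lattices. It gives a zero-one law for $\psi$-Dirichlet matrices with respect to every norm in every dimension. Such laws were known for the supremum norm and for the Euclidean norm in the plane. For the supremum norm we also remove all regularity assumptions on the radius of the target, which answers a question of Str\"ombergsson and Yu.
\end{abstract}
\maketitle

\section{Introduction}

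Suppose that a flow $\{a_s\}$ preserves a probability measure $\mu$, and that $\{B_s\}_{s\ge0}$ is a family of small sets. The shrinking target problem concerns the set $B_\infty$ of points $x$ such that $a_sx\in B_s$ for arbitrarily large $s$. This set is null if the measures of the thickened targets $\bigcup_{0\le\tau\le1}a_{-\tau}B_{k+\tau}$, $k\in\N$, have a finite sum. A \emph{dynamical Borel-Cantelli lemma} asserts that it is conull otherwise. For neighborhoods of cusps such results go back to Sullivan \cite{Su} and Kleinbock and Margulis \cite{KM}. We study the compact targets which arise in uniform Diophantine approximation.

Let $d=m+n$ with $m,n\ge 1$, let $G=\SL_d(\R)$, and let $X=G/\SL_d(\Z)$ be the space of unimodular lattices, with Haar probability measure $\mu$. Fix positive weights with $\sum\alpha_i=\sum\beta_j=1$, and put
$$H=\diag(H_1,\dots,H_d)=\diag(\alpha_1,\dots,\alpha_m,-\beta_1,\dots,-\beta_n),\qquad a_s=e^{sH}.$$
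The lattices $\Lambda_A=\left(\begin{smallmatrix}I_m&A\\0&I_n\end{smallmatrix}\right)\Z^d$, $A\in M_{m,n}(\R)$, form a torus $\cY\subset X$. We write $\Leb$ for its Lebesgue probability measure. Given a norm $\nu$ on $\R^d$, with open unit ball $\cB$, define
$$\Delta(\Lambda)=\max_{v\in\Lambda\ssm\{0\}}\log\frac1{\nu(v)},\qquad K_r=\{\Lambda\in X\mid\Delta(\Lambda)\le r\}.$$
The sets $K_r$ are compact. We always scale $\nu$ so that $\min_X\Delta=0$; the supremum norm already has this property. Then $K_0$ is the \emph{critical locus} of $\nu$, which corresponds to the densest lattice packings of $\cB$. For a positive function $r(\cdot)$ put
$$B_\infty(r)=\{\Lambda\in X\mid a_s\Lambda\in K_{r(s)}\text{ for arbitrarily large }s\}.$$

Following Kleinbock and Rao \cite{KR1,KR2}, call $A$ \emph{$\psi$-Dirichlet} with respect to $\nu$ if, for all large $t$, the lattice $\Lambda_A$ has a nonzero point in
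\begin{equation}\label{box}
\diag\big(\psi(t)^{\alpha_1},\dots,\psi(t)^{\alpha_m},t^{\beta_1},\dots,t^{\beta_n}\big)\,\cB .
\end{equation}
For the supremum norm and equal weights ($\alpha_i=1/m$, $\beta_j=1/n$) this is the classical system $\|Aq-p\|^m<\psi(t)$, $\|q\|^n<t$. When $m=n=1$, Kleinbock and Wadleigh \cite{KW} found a zero-one law for that system by means of continued fractions. From it Kleinbock and Yu \cite{KY} deduced the following.

\begin{thmKY}
Let $d=2$ and let $\nu$ be the supremum norm. Let $r(\cdot)$ be positive, continuous and non-increasing, with $s+r(s)$ non-decreasing. Then $\mu(B_\infty(r))$ is $0$ or $1$ according as $\sum_k r(k)\log(1/r(k))$ converges or diverges, provided that $r(s)<1$ for large $s$.
\end{thmKY}

To describe the later work, set
$$\varkappa=\frac{d^2+d-4}2,\qquad\lambda=\frac{d(d-1)}2,\qquad\phi(x)=x^\varkappa\log^\lambda(1+1/x).$$
The function $\phi$ is increasing, and $\phi(2x)\le2^\varkappa\phi(x)$. For the supremum norm, Kleinbock, Str\"ombergsson and Yu \cite{KSY} showed that $\mu(K_r)$ has order $r\phi(r)$, and they proved a zero-one law under an extra condition in the divergence case. That condition was recently removed by Str\"ombergsson and Yu \cite{SY}.

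\begin{thmSY}
Let $\nu$ be the supremum norm. Let $\psi$ be positive, continuous and non-increasing, with $F(t):=1-t\psi(t)>0$. Assume that for some $C$
\begin{equation}\label{quasi}
F(t_2)\le CF(t_1)\quad\text{whenever }t_1\le t_2\le2t_1.
\end{equation}
Then almost every (resp.\ almost no) $A$ is $\psi$-Dirichlet if $\sum_k\phi(F(k))/k$ converges (resp.\ diverges).
\end{thmSY}

Whether \eqref{quasi} can be substantially weakened is left open in \cite[Remark 1.1]{SY}. Analogues over the Gaussian and Eisenstein integers are proved in \cite{PRYZ}. Dirichlet's theorem for other norms was studied in \cite{AD,KR1,KR2}. To our knowledge, the only zero-one law of this kind for another type of norm on $\R^d$ is that of \cite{KR1}, for the Euclidean norm with $d=2$. In all these zero-one laws the critical locus is known explicitly. For a general norm it is unknown, and this is so even for the Euclidean norm in most dimensions.

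Our main result covers all norms. For $r>0$ put
$$T_r=\bigcup_{0\le\tau\le1}a_{-\tau}K_r,\qquad\Phi(r)=\mu(T_r).$$
Throughout, $\PP$ denotes either of the measures $\mu$ and $\Leb$.

\begin{thm}\label{main}
Let the dimensions $m,n$, the weights and the norm $\nu$ be arbitrary.
\begin{enumerate}
\item[(a)] For every non-increasing $r:[0,\infty)\to(0,\infty)$, the measure $\PP(B_\infty(r))$ is $0$ or $1$ according as $\sum_k\Phi(r(k))$ converges or diverges.
\item[(b)] Let $(r_k)$ be any bounded sequence of positive numbers such that $\Sigma_N:=\sum_{k=1}^N\Phi(r_k)\to\infty$. Then for every $\varepsilon>0$ and $\PP$-almost every $\Lambda$,
$$\#\{1\le k\le N\mid a_k\Lambda\in T_{r_k}\}=\Sigma_N+O_{\Lambda,\varepsilon}\big(\Sigma_N^{1/2}\log^{3/2+\varepsilon}\Sigma_N\big)\qquad(N\to\infty).$$
\end{enumerate}
\end{thm}

We write $x\ll y$ or $x=O(y)$ if $|x|\le Cy$ for a constant $C$, and $x\asymp y$ if $x\ll y\ll x$. Constants may always depend on $\nu$, on $H$ and on an upper bound for the radii.

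For the supremum norm we can treat a completely arbitrary radius function. We do not prove such a statement for other norms.

\begin{thm}\label{sup}
Let $\nu$ be the supremum norm and let $r:[0,\infty)\to(0,1]$ be any function. Let $r^*(s)=\sup_t\big(r(t)-|s-t|\big)$ be its least $1$-Lipschitz majorant. Then $\PP(B_\infty(r))$ is $0$ or $1$ according as $\int_0^\infty\phi(r^*(s))\,ds$ converges or diverges.
\end{thm}

The Dani correspondence turns these theorems into the following zero-one laws.

\begin{cor}\label{dirichlet}
Let $\psi$ be positive, continuous and non-increasing, with $t\psi(t)<1$.
\begin{enumerate}
\item[(a)] Let $\nu$ be any norm, let the weights be equal, and let $t\psi(t)$ be non-decreasing. Then almost every (resp.\ almost no) $A$ is $\psi$-Dirichlet with respect to $\nu$ if
$$\sum_k\frac1k\,\Phi\Big(\frac1d\log\frac1{k\psi(k)}\Big)$$
converges (resp.\ diverges).
\item[(b)] Theorem SY holds, for all weights, without the assumption \eqref{quasi}.
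\end{enumerate}
\end{cor}

We do not determine $\Phi$ for every norm, but in \S\ref{sec:measure} we prove the following.

\begin{thm}\label{measure}
As $r\to0$:
\begin{enumerate}
\item[(a)] if $\cB$ is semialgebraic, then $\Phi(r)\sim c\,r^p\log^q(1/r)$ for some $c>0$, some rational $p>0$ and some integer $q\ge0$;
\item[(b)] if $\nu$ comes from an inner product, then $\Phi(r)\asymp r^\varkappa$.
\end{enumerate}
\end{thm}

Thus for the Euclidean norm in any dimension, the series in Corollary \ref{dirichlet}(a) may be replaced by $\sum_k(1-k\psi(k))^\varkappa/k$. For the supremum norm one has $\Phi\asymp\phi$ by \cite{KY,KSY} (see also Lemma \ref{supmeasure}), so Theorem KY is a special case of Theorem \ref{main}(a).

As in \cite{KSY,SY}, we use effective equidistribution to control two hits which are far apart in time. This gives nothing for hits of $K_r$ that are at most about $\log(1/r)$ apart. In \cite{SY,PRYZ} such pairs are handled by disjointness statements derived from the explicit critical locus. Our substitute, proved in \S\ref{sec:short}, is the main new ingredient.

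\begin{thm}\label{short}
There is $\delta>0$, depending only on the weights, such that for every norm, all $s\ge0$ and all $0<r,r'\le e^{-7s}$,
$$\mu(T_r\cap a_{-s}T_{r'})\ll e^{-\delta s}\big(\Phi(r)+\Phi(r')\big).$$
\end{thm}

The idea is to attach a scale to each lattice in $K_r$. It is the least $\sigma$ for which the vectors of norm at most $e^{-r}+\sigma$ cannot all be lengthened simultaneously at a definite rate. Below this scale the target fills a fixed proportion of a ball about the lattice. At this scale, convexity of $\nu$ makes the target thin in a direction which the flow expands. Given two hits, we take a ball about the one with the larger scale, and show that only an exponentially small part of it can produce the other hit. Theorems \ref{main} and \ref{sup} and Corollary \ref{dirichlet} are then proved in \S\ref{sec:BC}.

\section{Measure estimates for the targets}\label{sec:measure}

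In this section we show that the targets have thin boundaries, and we prove Theorem \ref{measure}.

\subsection{Notation}
We use $|\cdot|$ for the Euclidean norm of vectors, linear functionals and matrices. The standard basis vectors are $e_p$ and the matrix units are $E_{pq}$. Let $\fg=\mathfrak{sl}_d(\R)$ and $D=d^2-1$, and let $\vol$ be the Haar measure on $G$ that agrees locally with $\mu$. Fix a right-invariant Riemannian metric on $G$, and let $U_\sigma$ be the open $\sigma$-ball about the identity. The balls of the induced metric on $X$ are the sets $U_\sigma\Lambda$. For $\sigma\le1$ we have $\mu(U_\sigma\Lambda)\asymp\sigma^D$ uniformly on compact sets, and
\begin{equation}\label{lip}
\Delta(g\Lambda)=\Delta(\Lambda)+O(\sigma)\qquad(g\in U_\sigma).
\end{equation}
Let $\delta\in(0,1]$ be the least of the numbers $|H_p|$ and the nonzero numbers $|H_p-H_q|$.

For a $1$-Lipschitz function $r:[0,1]\to\R$ we consider the compact set
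$$T[r]=\bigcup_{0\le\tau\le1}a_{-\tau}K_{r(\tau)},$$
where $K_r$ is empty for $r<0$.

\subsection{Regularity of the targets}

\begin{lem}\label{holder}
Let $r:[0,1]\to\R$ be $1$-Lipschitz, and put $\nu_\tau(v)=e^{r(\tau)}\nu(a_\tau v)$. The following hold for all $\sigma,\omega>0$, with constants depending on $r$ only through a bound for $|r|$.
\begin{enumerate}
\item[(a)] The set of $\Lambda$ for which there are $\tau\in[0,1]$ and linearly independent $v,w\in\Lambda$ with $|\nu_\tau(v)-1|\le\sigma$ and $|\nu_\tau(w)-1|\le\sigma$ has measure $O(\sigma^{1/2})$.
\item[(b)] $\mu(T[r]\ssm T[r-\omega])\ll\omega^{1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\sigma$ and $\omega$ are small. The norms $\nu_\tau$ are uniformly equivalent to $|\cdot|$, and $\log\nu_\tau(v)$ is uniformly Lipschitz in $\tau$.

(a) Using a grid of $O(1/\sigma)$ times, it suffices to prove the bound $O(\sigma^{3/2})$ for fixed $\tau$. If $d\ge3$, the mean value over $X$ of $\sum f(v,w)$, taken over independent pairs of lattice vectors, is $\iint f$ \cite{Si,Ro}. This gives $O(\sigma^2)$.

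If $d=2$, we may assume that $j=\det(v,w)$ is a fixed positive integer, since it is bounded. The integer matrices of determinant $j$ form finitely many $\SL_2(\Z)$-orbits. By unfolding, it suffices to bound the invariant measure of the set of pairs on the hypersurface $\det=j$ with both entries in the shell $|\nu_\tau-1|\le\sigma$. Dilate this set by all factors in $[1,1+\sigma]$ and use polar coordinates in $\R^2\times\R^2$. This shows that its measure is $\ll\sigma\operatorname{area}(S)$, where
$$S=\{(x,x')\mid|\det(p(x),p(x'))-j|\le C\sigma\}$$
and $p$ parametrizes the curve $\nu_\tau=1$ by arclength. For fixed $x$, the inequality $|\det(p'(x),p(x'))|<\sqrt\sigma$ confines $x'$ to two arcs of length $O(\sqrt\sigma)$. For fixed $x'$, the function $x\mapsto\det(p(x),p(x'))$ is monotone on each of two complementary arcs, because the curve is convex. So the $x$ with $(x,x')\in S$ at which its derivative has size at least $\sqrt\sigma$ have measure $O(\sqrt\sigma)$. Hence $\operatorname{area}(S)\ll\sqrt\sigma$.

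(b) Put $\sigma=\omega^{2/3}$ and cut $[0,1]$ into closed intervals of length $\asymp\sigma$. Let $\Lambda\in T[r]\ssm T[r-\omega]$. Choose $\tau$ with $\nu_\tau\ge1$ on $\Lambda\ssm\{0\}$, and let $I$ be one of the intervals containing $\tau$. For every $\tau'\in I$ some nonzero $v\in\Lambda$ has $\nu_{\tau'}(v)<e^\omega$. All these vectors satisfy $1\le\nu_\tau(v)\le1+O(\sigma)$, and hence are primitive.

If two of them are independent, then by (a) the lattice lies in a set of measure $O(\sqrt\sigma)$. Otherwise they form a single pair $\pm v$, and $1\le\max_{\tau'\in I}\nu_{\tau'}(v)<e^\omega$. This maximum is a norm in $v$, so by Siegel's formula \cite{Si} such lattices have measure $O(\omega)$ for each $I$. The total is $O(\sqrt\sigma+\omega/\sigma)=O(\omega^{1/3})$.
\end{proof}

Suppose that $\bar r:=\max r>0$. Then $T[r-2\bar r]$ is empty, while by \eqref{lip} the set $T[r]$ contains a ball of radius $\asymp\bar r$. Therefore
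\begin{equation}\label{poly}
\bar r^{D}\ll\mu(T[r])\ll\bar r^{1/3}.
\end{equation}

\subsection{The size of the targets}

\begin{proof}[Proof of Theorem \ref{measure}]
(a) Choose $C$ such that every lattice in $T_1$ is $g\Z^d$ with $g\in G$ and $|g|\le C$. Among the representatives $g$ of a lattice with $|g|\le C$, select the lexicographically least. The selected matrices form a semialgebraic set $\mathcal F$, since only finitely many elements of $\SL_d(\Z)$ can relate two representatives. Up to a constant factor, $\Phi(r)$ is the Euclidean volume of
$$\{tg\mid0<t\le1,\ g\in\mathcal F,\ g\Z^d\in T_r\}\qquad(0<r\le1).$$
The last condition involves finitely many integer vectors, and the exponential function only on a bounded interval. So these sets form a globally subanalytic family.

By the theorem of Comte, Lion and Rolin \cite{CLR}, the volume in such a family is a polynomial in finitely many globally subanalytic functions of the parameter and their logarithms. Expanding these functions at $0$, we obtain a finite sum $\Phi(r)=\sum_jf_j(r)\log^j(1/r)$ with convergent Puiseux series $f_j$. By \eqref{poly} the sum is nonzero, and its leading term has the stated form.

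(b) We use Voronoi's theory \cite[Chapter 3]{Ma}: every critical lattice is perfect and eutactic, and there are finitely many perfect lattices up to similarity. So $K_0$ is a finite union of orbits of the compact group $\mathrm{SO}(\nu)$, and is a submanifold of codimension $\varkappa+1$. Let $\Lambda\in K_0$ and let $W\ne0$ be traceless and self-adjoint for the given inner product. Perfection and eutaxy imply that $\langle Wv,v\rangle<0$ for some minimal vector $v$ of $\Lambda$. Hence $\Delta(e^W\Lambda)\asymp|W|$ for small $W$. By the polar decomposition and compactness, $\Delta\asymp\dist(\cdot,K_0)$ on $K_1$.

The matrix $H$ has nonzero real eigenvalues, so it is not in the Lie algebra of $\mathrm{SO}(\nu)$. Thus $(\tau,\Lambda)\mapsto a_{-\tau}\Lambda$ is an immersion of $[0,1]\times K_0$, of codimension $\varkappa$. The set $T_r$ lies between two neighborhoods of its image with radii $\asymp r$, and the claim follows.
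\end{proof}

\begin{lem}\label{supmeasure}
For the supremum norm and every $1$-Lipschitz $r:[0,1]\to(0,1]$, we have $\mu(T[r])\asymp\int_0^1\phi(r(\tau))\,d\tau$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.3]{KSY}, $\mu(K_x)\asymp x\phi(x)$ for $0<x\le2$. Put $s_0=0$ and $s_{i+1}=s_i+r(s_i)/2$, and keep the terms lying in $[0,1]$. There are at least two. On $[s_i,s_{i+1}]\cap[0,1]$ we have $\frac12\le r/r(s_i)\le\frac32$. So for each fixed $c\in(0,2]$ the integral is $\asymp\sum_i\mu(K_{cr(s_i)})$.

The function $f(s)=\Delta(a_s\Lambda)$ is $1$-Lipschitz. Hence $T[r]\subset\bigcup_ia_{-s_i}K_{2r(s_i)}$, which gives the upper bound.

For $\Lambda\in T_1$, the function $f$ is non-negative and piecewise linear on $[0,1]$. It has $O(1)$ pieces, with slopes of absolute value at least $\delta$. Distinct points $s_i,s_j$ are at least $\frac13\max(r(s_i),r(s_j))$ apart. So each piece contains at most one $s_i$ with $f(s_i)\le\delta r(s_i)/4$. The subsets $a_{-s_i}K_{\delta r(s_i)/4}$ of $T[r]$ therefore have bounded overlap, which gives the lower bound.
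\end{proof}

\section{The short return estimate}\label{sec:short}

We derive Theorem \ref{short} from the following description of the targets by scale.

\begin{prop}\label{scales}
For every sufficiently small $r>0$ there are compact sets $K_r(\sigma)\subset K_r$, increasing in $\sigma\in(0,1]$, and a set $T_r^+$ with $\mu(T_r^+)\ll\Phi(r)$, such that the sets $T_r(\sigma)=\bigcup_{0\le\tau\le1}a_{-\tau}K_r(\sigma)$ have the following properties. All constants are independent of $r$.
\begin{enumerate}
\item[(i)] $T_r(C\sqrt r)=T_r$ for some constant $C$, and $\mu(T_r(\sigma))\to0$ as $\sigma\to0$.
\item[(ii)] If $\Lambda\in T_r\ssm T_r(\sigma)$, then $\mu(U_\sigma\Lambda\cap T_r^+)\gg\sigma^D$.
\item[(iii)] If $\Lambda\in T_1$, $|s|$ is sufficiently large and $\sigma\le e^{-3|s|}$, then
$$\vol\{g\in U_\sigma\mid a_sg\Lambda\in T_r(\sigma)\}\ll e^{-\delta|s|}\sigma^D.$$
\end{enumerate}
\end{prop}

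\begin{proof}[Proof of Theorem \ref{short}, assuming Proposition \ref{scales}]
We may assume that $s$ is large. For $\Lambda\in T_r$ put $\rho(\Lambda)=\inf\{\sigma\mid\Lambda\in T_r(\sigma)\}$, and define $\rho'$ on $T_{r'}$ in the same way. By (i) these functions are positive almost everywhere, and they are at most $Ce^{-7s/2}\le e^{-3s}/3$. Let
$$\Omega=\{\Lambda\in T_r\cap a_{-s}T_{r'}\mid0<\rho'(a_s\Lambda)\le\rho(\Lambda)\}.$$
Vitali's covering lemma gives countably many $\Lambda_j\in\Omega$, with $\rho_j=\rho(\Lambda_j)$, such that the balls $U_{\rho_j}\Lambda_j$ are disjoint and each $\Lambda\in\Omega$ lies in some $U_{3\rho_j}\Lambda_j$ with $\rho(\Lambda)\le2\rho_j$. For this $j$ we have $a_s\Lambda\in T_{r'}(3\rho_j)$. Apply (iii) with $\sigma=3\rho_j$, and then (ii) with $\sigma=\rho_j/2$:
$$\mu(\Omega)\ll e^{-\delta s}\sum_j\rho_j^D\ll e^{-\delta s}\mu(T_r^+)\ll e^{-\delta s}\Phi(r).$$
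On the part where $\rho(\Lambda)\le\rho'(a_s\Lambda)$, the same argument applies to the lattices $a_s\Lambda$, with $r,r'$ interchanged and $-s$ in place of $s$.
\end{proof}

In \S\S\ref{ss:conf}--\ref{ss:proof} we prove the proposition assuming that $\cB$ is not a parallelogram in the plane. That case is treated in \S\ref{ss:par}.

\subsection{Balanced configurations}\label{ss:conf}
A linear functional $\ell$ \emph{supports} $\nu$ at $v$ if $\ell\le\nu$ and $\ell(v)=\nu(v)$. A \emph{configuration} consists of a lattice $\Lambda\in X$, nonzero vectors $z_1,\dots,z_k\in\Lambda$ that are distinct up to sign, functionals $\ell_i$ supporting $\nu$ at $z_i$, and numbers $c_i\ge0$ with sum $1$. It is \emph{$\epsilon$-balanced} if
$$\Big|\sum_ic_i\ell_i(Wz_i)\Big|\le\epsilon|W|\qquad\text{for all }W\in\fg.$$
This is an approximate form of Voronoi's eutaxy condition. Call a configuration \emph{exact} if it is $0$-balanced, $\Lambda\in K_0$ and all $\nu(z_i)=1$. In that case
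\begin{equation}\label{eutaxy}
\sum_ic_i\ell_i(Wz_i)=\frac{\tr W}d\quad\text{for every matrix }W,\qquad\text{that is,}\qquad\sum_ic_i\,z_i\otimes\ell_i=\frac1dI_d.
\end{equation}
In particular, the $z_i$ span $\R^d$ and the $\ell_i$ span the dual space.

Let $\fu$ be the span of the $E_{pq}$ with $H_p>H_q$. For an exact configuration put $h_i=\ell_i(Hz_i)$, and define functionals $M_i$ on $\fu$ by $M_i(W)=\ell_i(Wz_i)$.

\begin{lem}\label{cases}
After renumbering, every exact configuration satisfies one of the following:
\begin{enumerate}
\item[(A)] $h_1M_2-h_2M_1\ne0$;
\item[(B)] $d\ge3$ and all $h_i$ are nonzero;
\item[(C)] $M_1$ and $M_2$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Write $z_{i,q}$ for the coordinates of $z_i$, so that $M_i(E_{pq})=\ell_i(e_p)z_{i,q}$.

Let $d\ge3$. If $M_i=0$, then $H_p$ takes the same value for all $p$ with $\ell_i(e_p)z_{i,p}\ne0$. Since $\ell_i(z_i)=1$, this nonzero value is $h_i$. Thus $h_i=0$ implies $M_i\ne0$. It follows that (A) or (B) holds unless all $h_i$ vanish.

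Suppose that all $h_i$ vanish and that (C) fails for every numbering. Then all $M_i$ are nonzero multiples of one functional $Z$. Choose $E_{pq}\in\fu$ with $Z(E_{pq})\ne0$, and an index $o\ne p,q$. If $H_o<H_p$, then $z_{i,o}/z_{i,q}=Z(E_{po})/Z(E_{pq})$ for all $i$, so the $z_i$ lie in a hyperplane. Otherwise $H_o>H_q$ and $\ell_i(e_o)/\ell_i(e_p)=Z(E_{oq})/Z(E_{pq})$, so the $\ell_i$ lie in a hyperplane. Both conclusions contradict \eqref{eutaxy}.

Now let $d=2$. By our normalization, a lattice with no nonzero point in $\cB$ has covolume at least $1$. By Minkowski's theorem, $\cB$ has area at most $4$. If $z\ne\pm z'$ are $\nu$-unit vectors of $\Lambda$, then the parallelogram with vertices $\pm z,\pm z'$ is a proper subset of $\overline\cB$. Hence $|\det(z,z')|=1$. In particular, $\Lambda$ has at most three pairs of unit vectors.

We claim that $\ell_i(z_j)\ne0$ for $i\ne j$. Otherwise $(\ell_i,\ell_j)$ are area-preserving coordinates in which $\cB\subsetneq(-1,1)^2$. After changing a sign we may assume that $(1,1)\notin\overline\cB$. For small $t>0$, the only nonzero points of the lattice $\Z(1,-t)+\Z(-t,1)$ in the open square are $\pm(1-t,1-t)$, and these are not in $\cB$. This lattice has covolume $1-t^2<1$, which proves the claim.

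If $k=2$, then \eqref{eutaxy} gives $\ell_1(z_2)=0$. So $k=3$, and the $\pm z_i$ are all the unit vectors of $\Lambda$. Suppose that (A) fails for every numbering. Then some nonzero $W\in\R H+\R E_{12}$ satisfies $\ell_i(Wz_i)=0$ for all $i$, and so $\nu(z_i+tWz_i)\ge1$. For small $t$, the lattice $(I_2+tW)\Lambda$ thus has no nonzero point in $\cB$. Its covolume is $1+t^2\det W$. Hence $\det W\ge0$, that is, $W\in\R E_{12}$, and $\ell_i(e_1)z_{i,2}=0$ for all $i$. Choose $j$ with $\ell_j(e_1)\ne0$; then $z_j\in\R e_1$. For $i\ne j$ we get $z_{i,2}\ne0$, and therefore $\ell_i(z_j)=0$. This contradicts the claim.
\end{proof}

\subsection{Transversality}

\begin{lem}\label{thin}
For every exact configuration, with data $(z_i,\ell_i,c_i)$, there is $\eta>0$ with the following property. Let $\Lambda\in T_1$ and $R>0$, let $|s|$ be sufficiently large, and let $\sigma\le e^{-5|s|/2}$. Let $\cE$ be the set of $g\in U_\sigma$ such that, for some $|\tau|\le\eta$, the lattice $a_{s+\tau}g\Lambda$ lies in $K_1$ and contains vectors $w_i$ with supporting functionals $\ell_i'$ satisfying
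$$|w_i-z_i|\le\eta,\qquad|\ell_i'-\ell_i|\le\eta,\qquad R\le\nu(w_i)\le R+\sigma\qquad(1\le i\le k).$$
Then $\vol(\cE)\ll e^{-\delta|s|}\sigma^D$, uniformly in $\Lambda$ and $R$.
\end{lem}

\begin{proof}
After permuting coordinates, $-H$ has the same form as $H$, with $m$ and $n$ interchanged. So we may assume that $s>0$. Constants below may depend on the configuration, but not on $\eta$. We first take $\eta$ small and then $s$ large.

Write $w_i=a_{s+\tau}gv_i$ with $v_i\in\Lambda$. We have $a_sga_{-s}=I_d+O(e^{-s/2})$ for $g\in U_\sigma$. So if $\cE$ is nonempty, then $a_s\Lambda$ lies in a fixed compact set and
\begin{equation}\label{near}
a_sv_i=z_i+O(\eta).
\end{equation}
Hence there are $O(1)$ possible tuples $(v_i)$. We fix one and replace $\cE$ by the corresponding subset; in case (C) we will subdivide once more. All these subsets are closed in $U_\sigma$.

We will find $Y\in\fg$ with $|Y|\ll1$ such that
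\begin{equation}\label{goal}
g\in\cE,\quad e^{tY}g\in\cE,\quad0<t\le\sigma\qquad\Longrightarrow\qquad t\ll\sigma e^{-\delta s}.
\end{equation}
This gives $\gg e^{\delta s}$ disjoint translates $e^{tY}\cE$ inside a ball of radius $O(\sigma)$, which proves the lemma.

Put $b_i=e^{-\delta s}a_sYv_i$. Our choices will ensure that $b_i=O(1)$ for every index $i$ that is used. Let $g$ and $t$ be as in \eqref{goal}, and mark the data belonging to $e^{tY}g$ with a tilde. Put $\theta=\tilde\tau-\tau$ and $u=te^{\delta s}$. We must show that $u\ll\sigma$. Since $(e^{tY}-I_d)g=tY+O(\sigma^2)$, $|v_i|\ll e^s$ and $\sigma^2e^{2s}\le\sigma$, we have
$$\tilde w_i=a_\theta w_i+u\,a_{\tilde\tau}b_i+O(\sigma),\qquad w_i=a_{-\theta}\tilde w_i-u\,a_\tau b_i+O(\sigma).$$
The supporting property gives $\ell_i'(\tilde w_i)\le\nu(\tilde w_i)\le\ell_i'(w_i)+\sigma$, and the same holds with the two sets of data interchanged. Therefore
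\begin{equation}\label{two}
\begin{aligned}
\ell_i'(a_\theta w_i-w_i)+u\,\ell_i(b_i)&\le C(\sigma+\eta u),\\
\tilde\ell_i'(a_{-\theta}\tilde w_i-\tilde w_i)-u\,\ell_i(b_i)&\le C(\sigma+\eta u).
\end{aligned}
\end{equation}
The first terms on the left are $h_i\theta+O(\eta|\theta|)$ and $-h_i\theta+O(\eta|\theta|)$. Hence
$$h_i\theta+\ell_i(b_i)u=O\big(\sigma+\eta(u+|\theta|)\big).$$
If $\eta$ is small, the equations for $i=1,2$ give $u\ll\sigma$ as soon as
\begin{equation}\label{det}
|h_1\ell_2(b_2)-h_2\ell_1(b_1)|\gg1.
\end{equation}
We now go through the cases of Lemma \ref{cases}.

\smallskip
\emph{Case} (A). Fix $W\in\fu$ with $h_1M_2(W)\ne h_2M_1(W)$, and put $Y=e^{\delta s}a_{-s}Wa_s$. Then $|Y|\ll1$ by the definition of $\delta$. By \eqref{near} we have $b_i=Wz_i+O(\eta)$, and \eqref{det} follows.

\smallskip
\emph{Case} (B). Write $v_i=(x_i,y_i)\in\R^m\times\R^n$. By \eqref{near} we have $|x_i|\ll e^{-\delta s}$. But $v_i$ is a nonzero vector of a lattice in the compact set $T_1$, so $|y_i|\gg1$. We take
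$$Y=e^{\delta s}(a_{-s}\xi)\otimes\chi,$$
where $\xi\in\R^m\times\{0\}$ and $\chi$ is a functional of the last $n$ coordinates. Then $Y\in\fg$ and $b_i=\chi(v_i)\xi$. We arrange, after renumbering, that $\ell_1(b_1)=1$ and $\ell_2(b_2)=0$. This gives \eqref{det}, because no $h_i$ vanishes.

If $m\ge2$, choose the numbering so that $\ell_1,\ell_2$ are independent on $\R^m\times\{0\}$ and $|y_2|\le|y_1|$. Take $\xi$ with $\ell_1(\xi)=1$ and $\ell_2(\xi)=0$, and put $\chi(x,y)=\langle y,y_1\rangle/|y_1|^2$. Then $Y$, $b_1$ and $b_2$ are bounded, as required.

If $m=1$, then $\alpha_1=1$ and $n\ge2$. Choose the numbering so that $\ell_1(e_1)\ne0$, and put $\xi=e_1/\ell_1(e_1)$. Let $y_i'$ be the $\R^n$-component of $a_sv_i$, so that $|y_1'|\gg e^{-s}$. Since the $z_i$ span $\R^d$, \eqref{near} shows that some $y_i'$, say $y_2'$, has distance $\gg1$ from the line $\R y_1'$. Then $\dist(y_1',\R y_2')\gg e^{-s}$. So there is a functional $\chi'$ of the last $n$ coordinates with
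$$\chi'(y_1')=1,\qquad\chi'(y_2')=0,\qquad|\chi'|\ll e^s.$$
Put $\chi=\chi'\circ a_s$. Then $|\chi|\ll e^{(1-\delta)s}$ and $|a_{-s}\xi|\ll e^{-s}$, so $|Y|\ll1$. Also $b_1=\xi$ and $b_2=0$.

\smallskip
\emph{Case} (C). Here all $h_i$ may vanish, and we use convexity in time instead of \eqref{det}. For $j=1,2$ put $c_{ji}=C_0c_i$ for $i\ne j$, and $c_{jj}=1+C_0c_j$. By \eqref{eutaxy}, for a large constant $C_0$,
$$\sum_ic_{ji}M_i=M_j,\qquad\sum_ic_{ji}\ell_i(H^2z_i)=\ell_j(H^2z_j)+\frac{C_0\tr H^2}d>0.$$
So for small $\eta$ the functions $f_j(x)=\sum_ic_{ji}\ell_i'(a_xw_i)$ are convex on $[-2\eta,2\eta]$. Covering $\cE$ by four subsets, we may fix signs $\varsigma_1,\varsigma_2\in\{\pm1\}$ and require $\varsigma_jf_j'(0)\ge0$ for the data of each point.

Choose $W\in\fu$ with $M_1(W)=\varsigma_1$ and $M_2(W)=-\varsigma_2$, and define $Y$ as in case (A). Summing \eqref{two} with the weights $c_{ji}$ and using convexity, we get
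$$f_j'(0)\theta+uM_j(W)\le C'(\sigma+\eta u),\qquad-\tilde f_j'(0)\theta-uM_j(W)\le C'(\sigma+\eta u).$$
Take $j=1$ if $\theta\ge0$, and $j=2$ otherwise. Then each of $f_j'(0)\theta$ and $\tilde f_j'(0)\theta$ is zero or has the sign of $M_j(W)$. So one of the two left-hand sides is at least $u$, and $u\ll\sigma$.
\end{proof}

\subsection{Construction of the scales}\label{ss:proof}

\begin{proof}[Proof of Proposition \ref{scales} when $\cB$ is not a parallelogram]
The configurations with $\Lambda\in K_1$ and all $\nu(z_i)\le2$ have boundedly many vectors, and form a compact space. The exact ones form a closed subset. Cover this subset by finitely many of the open sets
$$\{|w_i-z_i|<\eta,\ |\ell_i'-\ell_i|<\eta\ \text{ for all }i\}$$
supplied by Lemma \ref{thin}. By compactness there is $\epsilon\in(0,1/4)$ such that these sets contain every $\epsilon$-balanced configuration whose lattice is in $K_\epsilon$ and whose vectors have norm at most $1+\epsilon$. Fix this $\epsilon$.

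For $r\le\epsilon$, let $K_r(\sigma)$ be the set of lattices in $K_r$ that carry an $\epsilon$-balanced configuration with all vectors of norm at most $e^{-r}+\sigma$. Put $T_r^+=T_r$. To prove (iii), apply Lemma \ref{thin} with $R=e^{-r}$ to each of the finitely many chosen configurations, at the times of an $\eta$-dense finite subset of $[s,s+1]$.

Next let $\Lambda'\in K_r\ssm K_r(\sigma)$. Choose one $v$ from each pair $\pm v$ of nonzero vectors of $\Lambda'$ with $\nu(v)\le e^{-r}+\sigma$, and a supporting functional $\ell_v$. The convex hull of the functionals $W\mapsto\ell_v(Wv)$ on $\fg$ misses the closed $\epsilon$-ball about $0$. So there is a unit $W\in\fg$ with $\ell_v(Wv)\ge\epsilon$ for all these $v$. (If there is no such $v$, any unit $W$ will do.) For $0<t\le1$ these vectors satisfy
$$\nu(e^{tW}v)\ge\ell_v(e^{tW}v)\ge e^{-r}+\epsilon t-O(t^2).$$
The vectors of norm greater than $e^{-r}+\sigma$ satisfy $\nu(e^{tW}v)\ge e^{-r}+\sigma-O(t)$. Take $t=c\sigma$ with a small constant $c$. Then all nonzero vectors of $e^{tW}\Lambda'$ have norm at least $e^{-r}+c\epsilon\sigma/2$.

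By \eqref{lip}, $K_r$ therefore contains a ball of radius $\asymp\sigma$ about $e^{tW}\Lambda'$. If $c$ and this ball are small enough, its image under $a_{-\tau}$ lies in $U_\sigma a_{-\tau}\Lambda'\cap T_r$ for each $\tau\in[0,1]$. This proves (ii).

Since $\Delta\ge0$, we also have $e^{-r}+c\epsilon\sigma/2\le1$, and so $\sigma\ll r$. This proves the first part of (i). Finally, the vectors of an $\epsilon$-balanced configuration in $K_r$ cannot all lie on one line: test against a $W\in\fg$ with $|W|\le2$ that acts as the identity on that line. So $\mu(T_r(\sigma))\ll\sqrt\sigma$ by Lemma \ref{holder}(a).
\end{proof}

\subsection{Parallelograms}\label{ss:par}

\begin{proof}[Proof of Proposition \ref{scales} for parallelograms]
Write $\nu=\max(|\ell_1|,|\ell_2|)$, and let $z_1,z_2$ be the basis dual to $\ell_1,\ell_2$. Our normalization means that $\cB$ has area $4$, so we may assume that $\det(z_1,z_2)=1$. It is shown in the proof of the first lemma of \cite[\S3]{KY} that for $r<\log1.01$ every lattice in $K_r$ has a basis
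$$v_1=p_1z_1+t_1z_2,\quad v_2=t_2z_1+p_2z_2,\qquad e^{-r}\le p_i\le e^r,\quad|t_i|\le e^{-r},\quad p_1p_2-t_1t_2=1.$$
In particular $t_1t_2=O(r)$. Put $h=\ell_1(Hz_1)=-\ell_2(Hz_2)$. Let $K_r(\sigma)$ consist of the lattices in $K_r$ having such a basis with
$$r+|h|\min(|t_1|,|t_2|)\le\sigma.$$
Property (i) is clear. Put $T_r^+=\bigcup_{-1\le\tau\le2}a_{-\tau}K_{C_1r}$, with a large constant $C_1$. Then $\mu(T_r^+)\le3\Phi(C_1r)\ll\Phi(r)$ by Theorem \ref{measure}(a).

For (ii), let $\Lambda'\in K_r\ssm K_r(\sigma)$ and $g\in U_{c\sigma}$, with $c$ small. It suffices to find $|\tau|\le1$ with $a_\tau g\Lambda'\in K_{C_1r}$. By symmetry assume that $|t_1|\le|t_2|$. If $h=0$ or $|t_1|\le3r$, then $\sigma\ll r$, and $\tau=0$ works by \eqref{lip}.

Otherwise $\sigma\ll|t_1|\ll\sqrt r$. Also $t_1t_2<0$, since if not, one of $v_1\pm v_2$ would have norm less than $e^r-3r<e^{-r}$. The function $\tau\mapsto\ell_1(a_\tau gv_1)$ has value $p_1+O(c\sigma)$ at $0$, and derivative $h+O(\sqrt r+|\tau|)$. So it equals $p_1$ at some $\tau=O(c\sigma)$. The basis $a_\tau gv_1,a_\tau gv_2$ then has coordinates
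$$p_1'=p_1,\qquad t_i'=t_i+O(c\sigma),\qquad p_2'=(1+t_1't_2')/p_1.$$
For small $c$ the product $t_1't_2'$ is negative and $O(r)$, so $p_2'=1+O(r)$. A vector of this lattice has coordinates $(xp_1'+yt_2',\,xt_1'+yp_2')$ with $x,y\in\Z$. If $xy\ne0$, then in one of the coordinates both terms have the same sign. Hence every nonzero vector has norm at least $\min(p_1',p_2')\ge e^{-C_1r}$, as required.

For (iii), assume that $s>0$; the other sign is symmetric. The form $Q(x,y)=xy$, in the standard coordinates, is invariant under the flow. It satisfies
$$Q(pz_1+tz_2)=p^2Q(z_1)+hpt+t^2Q(z_2).$$
So if $a_sg\Lambda\in T_r(\sigma)$, there are $v\in\Lambda$, $i\in\{1,2\}$ and $\tau\in[0,1]$ with
$$a_{s+\tau}gv=z_i+O(\sqrt\sigma),\qquad Q(gv)=Q(z_i)+O(\sigma).$$
As in Lemma \ref{thin}, there are $O(1)$ possible pairs $(v,i)$, and we fix one. If $z_i\in\R e_1$, then $|v|\ll e^{-s}+e^s\sqrt\sigma\ll e^{-s/2}$, which is impossible for $\Lambda\in T_1$ and large $s$. So the second coordinate of $gv$ has size $\asymp e^s$. Replacing $g$ by $e^{tE_{12}}g$ therefore changes $Q(gv)$ by $\asymp te^{2s}$. Thus \eqref{goal} holds with $Y=E_{12}$, and (iii) follows.
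\end{proof}

\section{The Borel-Cantelli lemma and the zero-one laws}\label{sec:BC}

To treat Theorems \ref{main} and \ref{sup} together, let $r_k:[0,1]\to(0,\infty)$, $k\in\N$, be uniformly bounded $1$-Lipschitz functions. Put
$$A_k=a_{-k}T[r_k],\qquad p_k=\mu(A_k),\qquad L_k=\max(1,-\log\max r_k).$$
By \eqref{poly},
\begin{equation}\label{pk}
e^{-DL_k}\ll p_k\ll e^{-L_k/3}.
\end{equation}

We use exponential mixing and effective equidistribution in the form stated by Bj\"orklund and Gorodnik \cite[Theorem 2.1 and Corollary 2.4]{BG}, who build on work of Kleinbock and Margulis. There are $\gamma_0\in(0,1]$ and $l\in\N$ such that for $f_1,f_2\in C_c^\infty(X)$, $f_0\in C^\infty(\cY)$ and $0<s<s'$,
\begin{align}
\mu(f_1\cdot f_2\circ a_s)&=\mu(f_1)\mu(f_2)+O(e^{-\gamma_0s}\|f_1\|\|f_2\|),\label{mix}\\
\Leb(f_0\cdot f_1\circ a_s)&=\Leb(f_0)\mu(f_1)+O(e^{-\gamma_0s}\|f_0\|\|f_1\|),\label{eq1}\\
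\Leb(f_1\circ a_s\cdot f_2\circ a_{s'})&=\mu(f_1)\mu(f_2)+O(e^{-\gamma_0\min(s,s'-s)}\|f_1\|\|f_2\|).\label{eq2}
\end{align}
Here $\|\cdot\|$ is the $C^l$-norm.

\begin{lem}\label{long}
There is $\gamma>0$ such that for all $1\le j\le k$:
\begin{enumerate}
\item[(a)] $\mu(A_j\cap A_k)=p_jp_k+O(e^{-\gamma(k-j)})$;
\item[(b)] $\Leb(A_k)=p_k+O(e^{-\gamma k})$;
\item[(c)] $\Leb(A_j\cap A_k)\le\mu(A_j\cap A_k)+O(e^{-\gamma j}p_k+e^{-\gamma k})$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0<\omega\le1$, \eqref{lip} gives $U_\omega T[r]\subset T[r+C\omega]$. Mollify the indicator functions of $T[r_k\pm C\omega]$ at scale $\omega$. By Lemma \ref{holder}(b), we obtain $f_k^\pm\in C_c^\infty(X)$ with
$$0\le f_k^-\le1_{T[r_k]}\le f_k^+\le1,\qquad\mu(f_k^+-f_k^-)\ll\omega^{1/3},\qquad\|f_k^\pm\|\ll\omega^{-l}.$$
Put $\vartheta=\gamma_0/(8l)$. Part (a) follows from \eqref{mix} with $\omega=e^{-\vartheta(k-j)}$. Part (b) follows from \eqref{eq1} with $f_0=1$ and $\omega=e^{-\vartheta k}$. For (c) we use the bound $\|f\circ a_s\|\ll e^{2ls}\|f\|$ and consider three ranges, decreasing $\gamma$ when necessary.

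If $k-j\le\vartheta k$, take $\omega=e^{-\vartheta k}$. The function $f_j^+\cdot f_k^+\circ a_{k-j}$ has norm $O(e^{\gamma_0k/2})$ and integral $\mu(A_j\cap A_k)+O(\omega^{1/3})$. Applying \eqref{eq1} to it, with $f_0=1$ and $s=j\ge7k/8$, gives (c).

If $j\le\vartheta k$, use the scale $e^{-\vartheta j}$ for $f_j^+$ and $e^{-\vartheta k}$ for $f_k^+$. Apply \eqref{eq1} with $f_0=f_j^+\circ a_j|_\cY$, $f_1=f_k^+$ and $s=k$. Here $\|f_0\|\|f_1\|\ll e^{\gamma_0k/2}$, and $\Leb(f_0)=p_j+O(e^{-\gamma j})$ as in (b). Hence
$$\Leb(A_j\cap A_k)\le p_jp_k+O(e^{-\gamma j}p_k+e^{-\gamma k}).$$

If $\min(j,k-j)\ge\vartheta k$, the same bound follows from \eqref{eq2} with $\omega=e^{-\vartheta^2k}$. In the last two ranges $k-j\ge\vartheta k$, so (a) lets us replace $p_jp_k$ by $\mu(A_j\cap A_k)$.
\end{proof}

By part (b) and the classical Borel-Cantelli lemma,
\begin{equation}\label{conv}
\sum_kp_k<\infty\quad\Longrightarrow\quad\PP(\limsup A_k)=0.
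\end{equation}
The next proposition reduces the divergence case to an estimate over short windows. It requires no monotonicity. Results in the same spirit for cylinder sets appear in \cite{CK}.

\begin{prop}\label{criterion}
Suppose that there is $c>0$ such that
\begin{equation}\label{window}
\int_X\Big(\sum_{k\in J}1_{A_k}\Big)^2d\mu\ll\sum_{k\in J}p_k\qquad\text{for all finite $J\subset\N$ with }\operatorname{diam}J\le c\min_{k\in J}L_k.
\end{equation}
If $\Sigma_N=\sum_{k\le N}p_k\to\infty$, then for every $\varepsilon>0$ and $\PP$-almost every $\Lambda$,
$$\sum_{k\le N}1_{A_k}(\Lambda)=\Sigma_N+O_{\Lambda,\varepsilon}\big(\Sigma_N^{1/2}\log^{3/2+\varepsilon}\Sigma_N\big)\qquad(N\to\infty).$$
\end{prop}

\begin{proof}
Let $I\subset\N$ be a finite interval. We first show that
\begin{equation}\label{var}
\sum_{j,k\in I}\big(\mu(A_j\cap A_k)-p_jp_k\big)\ll\sum_{k\in I}p_k.
\end{equation}
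The left side is a variance, so only upper bounds are needed. By symmetry it suffices to consider the pairs with $L_j\le L_k$. Let $C$ be a large constant and fix $j$. By Lemma \ref{long}(a) and \eqref{pk}, the terms with $|k-j|\ge CL_j$ contribute $O(e^{-\gamma CL_j})=O(p_j)$. Each term with $|k-j|<CL_j$ and $L_k\ge CL_j$ is at most $p_k$. Together these contribute $O(L_je^{-CL_j/3})=O(p_j)$.

For each remaining pair there is $L\in\{1,2,4,\dots\}$ such that $|j-k|<2CL$ and both indices belong to
$$I_L=\{i\in I\mid L\le L_i<2CL\}.$$
Let $S_b$, $b\in\Z$, be the sum of $1_{A_i}$ over $i\in I_L\cap[bcL,(b+1)cL)$. By \eqref{window}, the pairs belonging to $L$ contribute at most
$$\sum_{|b-b'|\le2C/c+1}\int S_bS_{b'}\,d\mu\ll\sum_b\int S_b^2\,d\mu\ll\sum_{i\in I_L}p_i.$$
Each index lies in $O(1)$ of the sets $I_L$, so \eqref{var} follows.

Expanding the square, and using Lemma \ref{long}(b),(c) when $\PP=\Leb$, we deduce that
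$$\int\Big(\sum_{k\in I}(1_{A_k}-p_k)\Big)^2d\PP\ll\sum_{k\in I}q_k,\qquad q_k:=p_k+ke^{-\gamma k}.$$
We now apply a standard lemma \cite[Lemma 1.5]{Ha}. It states that if such a bound holds for all intervals $I$, with $q_k\ge p_k$ and $Q_N=\sum_{k\le N}q_k\to\infty$, then almost surely $\sum_{k\le N}(1_{A_k}-p_k)=O(Q_N^{1/2}\log^{3/2+\varepsilon}Q_N)$. Since $Q_N=\Sigma_N+O(1)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the functions $r_k$ to be constant, and let $c=1/7$. If $j\ne k$ belong to a set $J$ as in \eqref{window}, then $r_j,r_k\le e^{-7|j-k|}$. So Theorem \ref{short} gives
$$\mu(A_j\cap A_k)\ll e^{-\delta|j-k|}(p_j+p_k).$$
Summing over $J$ proves \eqref{window}, and Proposition \ref{criterion} gives (b).

If $r(\cdot)$ is non-increasing, then
$$\limsup_ka_{-k}T_{r(k+1)}\subset B_\infty(r)\subset\limsup_ka_{-k}T_{r(k)}.$$
So (a) follows from (b) and \eqref{conv}.
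\end{proof}

The next proof uses an observation which also underlies the disjointness argument of \cite{SY}: a lattice vector close to a coordinate axis keeps the orbit in the cusp for a long time. We apply it to the whole target and in both directions of time.

\begin{proof}[Proof of Theorem \ref{sup}]
By Haj\'os' theorem \cite{Hj} (see \cite[Theorem 2.3]{KSY}), every lattice in $K_0$ contains some $e_p$. On a compact set $\{g\in G\mid|g|\le C\}$ whose image covers $K_1$, consider the continuous semialgebraic functions
$$1-\min_{v\in\Z^d\ssm\{0\}}\nu(gv)\qquad\text{and}\qquad\min_p\min_{v\in\Z^d}|gv-e_p|.$$
The second vanishes wherever the first does. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, the second is bounded by a constant times a positive power of the first. So there is $b>0$ such that every lattice in $K_x$, $0<x\le1$, contains a vector $e_p+O(x^b)$ for some $p$.

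We verify \eqref{window}, with $c=b/2$, for arbitrary $1$-Lipschitz functions $r_k\le1$. We may assume that $L=\min_JL_k$ is large, since otherwise $\#J\ll1$. Suppose that $\Lambda\in A_{k_1}\cap A_{k_2}\cap A_{k_3}$ with $k_1<k_2<k_3$ in $J$. Choose $s_i\in[k_i,k_i+1]$ with $\Delta(a_{s_i}\Lambda)\le e^{-L}$, and a vector $v=e_p+O(e^{-bL})$ in $a_{s_2}\Lambda$. For $i=1,3$ we have
$$e^{-1}\le\nu(a_{s_i-s_2}v)\le e^{H_p(s_i-s_2)}+O(e^{-bL/2}).$$
Hence $k_2-k_1\ll1$ if $H_p>0$, and $k_3-k_2\ll1$ if $H_p<0$. Thus every $k\in J$ with $\Lambda\in A_k$ is within bounded distance of the first or the last such index. So $\sum_{k\in J}1_{A_k}\ll1$ pointwise, which implies \eqref{window}.

If $r$ is $1$-Lipschitz, take $r_k=r(k+\cdot)$, so that $B_\infty(r)=\limsup A_k$. The theorem then follows from Proposition \ref{criterion}, \eqref{conv} and Lemma \ref{supmeasure}. For general $r$ we have
$$B_\infty(r^*/2)\subset B_\infty(r)\subset B_\infty(r^*).$$
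Indeed, if $\Delta(a_s\Lambda)<r^*(s)$, then $\Delta(a_s\Lambda)\le r(t)-|s-t|$ for some $t$. This gives $|s-t|\le1$ and $\Delta(a_t\Lambda)\le r(t)$. Both $r^*$ and $r^*/2$ are $1$-Lipschitz, and $\phi(r^*/2)\asymp\phi(r^*)$. So the general case follows from the Lipschitz one.
\end{proof}

It remains to apply the Dani correspondence, as in \cite{KM,KW}. The values of $r(\cdot)$ on a bounded interval play no role below.

\begin{proof}[Proof of Corollary \ref{dirichlet}]
(a) The map $t\mapsto s=\frac md\log t-\frac nd\log\psi(t)$ is an increasing homeomorphism between half-lines. Put $r(s)=-\frac1d\log(t\psi(t))$, which is positive and non-increasing. The set \eqref{box} equals $e^{-r(s)}a_{-s}\cB$. So $A$ fails to be $\psi$-Dirichlet exactly when $\Lambda_A\in B_\infty(r)$. The difference $s-\log t=nr(s)$ is bounded. By monotonicity and Cauchy condensation, the series in the statement therefore converges if and only if $\sum_k\Phi(r(k))$ does. Now apply Theorem \ref{main}(a).

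(b) For $k\le t\le t'\le k+1$ we have $F(t')\ge F(t)-1/k$, since $\psi$ is non-increasing and $\psi(t)<1/t$. Also $\phi(x+y)\ll\phi(x)+\phi(y)$ and $\sum_k\phi(1/k)/k<\infty$. So the series in Theorem SY converges if and only if
\begin{equation}\label{integral}
\int^\infty\phi(F(t))\,\frac{dt}t<\infty.
\end{equation}
This time put $s=\frac12\log(t/\psi(t))$ and $r(s)=-\frac12\log(t\psi(t))$. Both $s-r(s)=\log t$ and $s+r(s)=-\log\psi(t)$ are non-decreasing, so $r$ is $1$-Lipschitz. The set \eqref{box} equals $a_{-s}\diag(e^{-|H_p|r(s)})\cB$. Hence the set of $\Lambda_A$ with $A$ not $\psi$-Dirichlet lies between $B_\infty(\delta r)\cap\cY$ and $B_\infty(r)\cap\cY$.

Suppose that $r(s)\ge1$ for arbitrarily large $s$. For the corresponding $t$ we have $F\ge1/2$ on $[t,2t]$, so \eqref{integral} fails. Theorem \ref{sup}, applied to the Lipschitz function $\min(\delta r,1)$, shows that almost no $A$ is $\psi$-Dirichlet.

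Otherwise $r\le1$ eventually, and then $F(t)=1-e^{-2r(s)}\asymp r(s)$. We have $dt/t=(1-r'(s))\,ds$. The integrals of $\phi(r)r'$ over intervals are bounded, since this is the derivative of a bounded Lipschitz function. So \eqref{integral} is equivalent to $\int^\infty\phi(r(s))\,ds<\infty$. Theorem \ref{sup}, applied to $r$ and to $\delta r$, completes the proof.
\end{proof}

\end{document}
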